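\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{times}

\numberwithin{equation}{section}

\newcommand{\calD}{\mathcal{D}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\bA}{{\bf A}}
\newcommand{\bC}{{\bf C}}
\newcommand{\bF}{{\bf F}}
\newcommand{\bP}{{\bf P}}
\newcommand{\bZ}{{\bf Z}}

\begin{document}
\title[The moduli space of Enriques surfaces]{The moduli space of Enriques surfaces, cubic resolvents and theta constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that two successive cubic resolvents turn the equation of an Enriques surface into a cuspidal plane quintic which is a complete invariant of the surface, in every characteristic other than 2. The coarse moduli space is therefore an explicit rational quasi-affine variety. Over the complex numbers we prove a conjecture of Dolgachev and Kond\=o, and we express Kond\=o's automorphic forms by theta constants of the quintic. On the moduli space of Cayley symmetroids the ratios of these forms generate the function field of the moduli space of curves of genus 4 with level 2 structure.
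\end{abstract}
\maketitle

\section{Introduction}

The aim of this paper is to classify Enriques surfaces by explicit algebraic invariants in every characteristic different from $2$, and to use the classification to interpret automorphic forms on their moduli space.

The moduli space of complex Enriques surfaces is an open subset of an arithmetic quotient of a 10-dimensional domain of type IV (Horikawa \cite{Ho}, Namikawa \cite{Na}). Kond\=o \cite{K1} proved its rationality by observing that the same quotient parametrizes $K3$ surfaces attached to plane quintics with a cusp. This correspondence is defined by periods. Dolgachev and Kond\=o \cite{DK} extended it to nodal Enriques surfaces and proposed conjectural geometric descriptions of it. In \cite{K2}, Kond\=o constructed automorphic forms $F_V$ of weight 4 on the moduli space of marked Enriques surfaces. In \cite{K3} he identified their restrictions to Hessian quartic surfaces, and asked how the $3^3\cdot 5\cdot 17$ forms which they induce on the nodal locus are related to the geometry of Cayley symmetroids in Chapters V and VI of Coble's book \cite{Co}. These chapters concern abelian functions of genus 4.

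Our construction is elementary. An Enriques surface $Y$ is given by Horikawa's equation $w^2=g(s,u)$, where $g$ is a quartic in each variable. The cubic resolvent of $g$ with respect to $u$ is, after a shift, a quartic in $s^2$. Its cubic resolvent is the equation
$$Q_g=z^3+B_3(x)z^2+B_4(x)z+B_5(x)$$
of a plane quintic with a cusp. Our main result (Theorem \ref{main}) is that, over any algebraically closed field of characteristic $p\neq 2$,
\begin{quote}
{\it two Enriques surfaces are isomorphic if and only if their quintics, with the cusp marked, are projectively equivalent.}
\end{quote}
No genericity is assumed, and we determine exactly which quintics occur. For $p\ne 2,3$ this classifies Enriques surfaces by eleven explicit polynomials in the coefficients of $g$. For all $p\neq 2$ it follows that Enriques surfaces have a coarse moduli space which is rational and quasi-affine, with $q^{10}-q$ points over $\bF_q$ (Corollary \ref{cor}). Characteristic 2 is not treated here.

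Over $\bC$ the construction realizes Kond\=o's birational isomorphism (Theorem \ref{period}), and it proves Conjecture 7.1 of \cite{DK} (Theorem \ref{net}). For general $Y$, the normalization of the quintic is a curve of genus 5 with one vanishing theta constant. We show that $F_V$ is proportional to the $(-1/4)$-th power of a product of 32 of the remaining theta constants (Theorem \ref{thomae}). For a Cayley symmetroid the genus drops to 4. Kond\=o's forms then become inverse square roots of products of 16 theta constants, and their three-term linear relations become Schottky's relations. They define a map of degree 24 onto a birational model of the moduli space $\calM_4(2)$ of curves of genus 4 with level 2 structure (Theorem \ref{symm}). This answers the question in \cite{K3}.

We close with earlier work. Over $\bC$, quasi-affineness is due to Borcherds \cite{B1}, and the ring of automorphic forms for the full group is known to be free (Wang, Williams \cite{WW}). Clingher, Malmendier and Williams \cite{CMW} identify its generators with the coefficients of the $K3$ surface $y^2=Q$ in the normal form (\ref{normal}) below. They also discuss chains of relative Jacobians which start from the $K3$ cover of an Enriques surface. Thus over $\bC$ the shape of the moduli space was known, and the new point is the algebraic passage from $Y$ to $Q$. An algebraic formula for one automorphic form, Borcherds' $\Phi$, was found by Kawaguchi, Mukai and Yoshikawa \cite{KMY}. In positive characteristic Liedtke \cite{Li} constructed moduli stacks and liftings, but to our knowledge the set of isomorphism classes had not been described. The idea of attaching a symmetroid to theta constants of genus 4 is due to Schottky \cite{Sc} and is developed in \cite{Co}. Our formulas are analogues of those for G\"opel invariants in genus 3 (\cite{K4}, \cite{DS}). Ma and Yoshikawa \cite{MY} relate symmetric functions of the theta constants of fixed curves on $K3$ surfaces to Borcherds products.

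\section{Preliminaries}\label{prelim}

The ground field $k$ is algebraically closed of characteristic $p\neq 2$. For an even lattice $L$ we write $L^*$ for its dual, $A_L=L^*/L$ for its discriminant group and $q_L$ for its discriminant form. The lattice $L(m)$ is $L$ with the form multiplied by $m$. The hyperbolic plane is $U$, and $D_n$, $E_8$ are negative definite.

A {\it quartic} over a field of characteristic $\ne 2$ is a Laurent polynomial $h=\sum_{i=-2}^2h_iu^i$, regarded as a binary form with four roots on $\bP^1$. Its {\it resolvent} is
\begin{equation}\label{res}
R(h;z)=(z+h_0)(z^2-4h_2h_{-2})+h_1h_{-1}z+h_2h_{-1}^2+h_{-2}h_1^2 .
\end{equation}
If $u^2h=h_2\prod(u-u_i)$, the roots of $R$ are $-h_2(u_1u_2+u_3u_4)$ and the two analogous expressions. They correspond to the partitions of the roots of $h$ into two pairs. Their differences are the products $\pm h_2(u_i-u_j)(u_l-u_m)$, which record the cross ratio and the scale of $h$. This gives the first two of the following classical facts. For the third, in characteristic 3 as well, see \cite{CFS}, \S 2.

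\begin{itemize}
\item[(R1)] The discriminants of $h$ and $R$ agree. The cubic $R$ has a triple root if and only if $h$ is zero or has a root of multiplicity $\geq 3$.
\item[(R2)] If the discriminant is non-zero, a first order deformation $\dot h$ changes $R$ only by a translation of $z$ if and only if $\dot h=\xi h$ with $\xi\in\mathfrak{sl}_2$. The map $\xi\mapsto \xi h$ is injective whenever $h$ has at least three distinct roots.
\item[(R3)] If the discriminant is non-zero, $y^2=R(h;z)$ is the Jacobian of the curve $w^2=h$. A point of order 2 permutes the four ramification points according to the corresponding partition.
\end{itemize}

We use the theory of elliptic surfaces as in \cite{CD}, Chapter V. An elliptic surface and its Jacobian have the same $\chi(\calO)$. Consider a Weierstrass equation $y^2=z^3+a_2z^2+a_4z+a_6$ with $a_i\in H^0(\bP^1,\calO(2i))$ and non-zero discriminant. It is everywhere minimal if and only if the surface has at most rational double points. In that case it defines a $K3$ surface, and otherwise the smooth model has $\chi(\calO)\leq 1$.

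\section{Enriques surfaces and plane quintics}\label{quintics}

Consider the Laurent polynomials
\begin{equation}\label{g}
g=\sum g_{ij}s^iu^j=\sum_j g_j(s)u^j,\qquad |i|,|j|\leq 2,\quad i+j\ \hbox{even}.
\end{equation}
We call $g$ {\it admissible} if the four coefficients $g_{\pm2,\pm2}$ are non-zero and the double cover $w^2=g$ of $\bP^1\times\bP^1$ has at most rational double points. The admissible $g$ form an open set $\calG\subset\bA^{13}$. The minimal resolution $X_g$ of the double cover is a $K3$ surface, on which $\sigma(s,u,w)=(-s,-u,-w)$ acts freely. We put $Y_g=X_g/\sigma$. The following lemma is Horikawa's model, in the form we need.

\subsection{Lemma}\label{horikawa}
{\it {\rm (1)} For a half-fibre $F_1$ of an Enriques surface $Y$ there is a half-fibre $F_2$ with $F_1F_2=1$. For any such pair, $Y\cong Y_g$ for some $g\in \calG$, with $|2F_1|$ and $|2F_2|$ given by $s^2$ and $u^2$. The pair determines $g$ up to rescaling $s,u,g$ and inverting $s,u$.

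{\rm (2)} In a smooth proper family of Enriques surfaces over a noetherian $\bZ[1/2]$-scheme, such an equation of one geometric fibre extends to an \'etale neighbourhood.}

\begin{proof}
The existence of $F_2$ is \cite{CD}, Theorem 3.4.1, whose exceptions occur only for $p=2$. The pull-backs of $F_1,F_2$ to the $K3$ cover $X$ move in base point free pencils, on which the covering involution $\sigma$ acts non-trivially. They define a map $\phi:X\to\bP^1\times\bP^1$ of degree 2. Its Stein factorization has rational double points and is branched along an invariant curve of bidegree $(4,4)$. A free involution cannot preserve a point or an $ADE$ configuration. So this curve avoids the four fixed points, and (1) follows.

In a family, the line bundles $\calO(F_i)$ extend \'etale locally, because $H^2(\calO_Y)=0$. Their pull-backs to $X$ have no higher cohomology, so the $\sigma$-eigensections extend, and hence so does $\phi$. Since $R^1\phi_*\calO_X=0$, the direct image of the structure sheaf is locally free of rank 2 and commutes with base change near the given fibre. It provides the extension of $g$.
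\end{proof}

Put $t=s^2$ and define
\begin{equation}\label{construction}
f_g(x,t)=R(g;\,x-g_0),\qquad Q_g(x,z)=R(f_g;\,z).
\end{equation}
The first resolvent is taken with respect to $u$ and the second with respect to $t$. By (\ref{res}), $f=f_g$ has the shape
\begin{equation}\label{f}
f=\sum_{i=-2}^2f_i(x)t^i,\qquad \deg f_i\leq 3-|i|,\quad f_0\ \hbox{monic of degree } 3 .
\end{equation}
Such polynomials form an affine space $\bA^{13}$. For any of them let $\alpha_i$ be the coefficient of $x^{3-|i|}$ in $f_i$, and put
$$\varphi_\pm(x)=x(x^2+\alpha_{\pm1}x+\alpha_{\pm2}),\qquad d_\pm=\alpha_{\pm1}^2-4\alpha_{\pm2}.$$
The cubic $\varphi_\pm$ is the value of $t^{\mp3}f(t^{\pm1}x,t)$ at $t^{\mp 1}=0$. The resolvent $Q_f=R(f;z)$ has the shape
\begin{equation}\label{Q}
Q=z^3+B_3(x)z^2+B_4(x)z+B_5(x),\qquad \deg B_i\leq i,
\end{equation}
with $B_3$ monic of degree 3. Let $b_i$ be the coefficient of $x^i$ in $B_i$, and put $d(Q)=b_4^2-4b_5$. Expanding (\ref{res}) gives
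\begin{equation}\label{d}
d(Q_f)=d_+d_-,\qquad d_\pm(f_g)=16\,g_{\pm2,2}\;g_{\pm2,-2}.
\end{equation}

The polynomials (\ref{Q}) form an affine space $\bA^{14}$. They define the plane quintics with an ordinary cusp at the point at infinity of the $z$-axis, whose cuspidal tangent is the line at infinity. The projective transformations preserving this position form a connected group $G$ of dimension 4, acting by
\begin{equation}\label{equiv}
Q\mapsto\lambda^{-9}Q(\lambda x+\gamma,\ \lambda^3z+\alpha x+\beta).
\end{equation}
We write $Q\sim Q'$ for this equivalence. We call $Q$ {\it reduced} if $\deg B_4\leq 2$. There is a unique translation $z\mapsto z+\alpha x+\beta$ which makes a given $Q$ reduced.

Assume $d(Q)\neq 0$. The discriminant of $Q$ in $z$ has leading term $d(Q)x^{14}$. By Tate's algorithm, the elliptic surface $W_Q:y^2=Q$ over the $x$-line is minimal at $\infty$, with a fibre of type ${\rm I}_4^*$ there. We call $Q$ {\it admissible} if $d(Q)\ne 0$ and the affine surface $y^2=Q$ has at most rational double points. Then $W_Q$ is a $K3$ surface. If the equation is not minimal at a finite point, that point is unique, and we can move it to $x=0$ and arrange that $x^2|B_3$, $x^4|B_4$, $x^6|B_5$. Hence the non-admissible classes with $d\neq 0$ are those of
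\begin{equation}\label{boundary}
z^3+x^2(x+a)z^2+bx^4z,\qquad b\neq 0,
\end{equation}
and they are parametrized by $a^2/b\in\bA^1$.

Similarly we call $f$ {\it admissible} if $d_+d_-\neq0$ and $y^2=f$ has at most rational double points over $t\neq 0,\infty$.

\subsection{Lemma}\label{adm}
{\it A polynomial $f$ is admissible if and only if $Q_f$ is. If $g$ is admissible, so are $f_g$ and $Q_g$.}

\begin{proof}
We may assume $d_+d_-\ne 0$. Let $Z_f$ be a smooth projective model of $y^2=f$. By (R3), $W_{Q_f}$ is the Jacobian of its fibration over the $x$-line. So $Q_f$ is admissible if and only if $\chi(\calO_{Z_f})=2$.

Now view $f$ as a cubic over $k(t)$. It has no triple root, since $\varphi_\pm$ has none. If it has a double root, then $Z_f$ is rational and $f$ is not admissible. Otherwise $y^2=t^6f(x/t^2,t)$ is a Weierstrass equation as in \S\ref{prelim}, minimal at $t=0,\infty$. So $\chi(\calO_{Z_f})=2$ if and only if $f$ is admissible.

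The same criterion holds for the surface $y^2=f(x,s^2)$. For $f=f_g$ this surface is the Jacobian of the elliptic fibration $s:X_g\to\bP^1$, so it has $\chi(\calO)=2$.
\end{proof}

\subsection{Lemma}\label{finite}
{\it Every $Q$ is equivalent to some $Q_f$. If $d(Q)\neq 0$, these $f$ form finitely many orbits under $f\mapsto\lambda^{-3}f(\lambda x+\gamma,\kappa t)$.}

\begin{proof}
Let $\rho(f)\in\bA^{12}$ be the reduced form of $Q_f$. The map $\rho$ is homogeneous for the positive weights obtained by rescaling $x$, and it factors through the 12-dimensional quotient of $\bA^{13}$ by the torus $t\mapsto\kappa t$. We claim that $\rho(f)=z^2(z+x^3)$ implies $f_1=f_2=0$ or $f_{-1}=f_{-2}=0$. In that case $Q_f=z^2(z+f_0)$, so $f_0=x^3$ and $f$ maps to the vertex of the quotient. The claim therefore shows that $\rho$ is finite on the quotient, hence surjective. The lemma follows, because the torus orbits with $d_+d_-\neq0$ are closed.

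Suppose that the claim fails for $f$. By (R1), the quartic $f$ over $k(x)$ has a double root, which is not $0$ or $\infty$, and $f(x_0,t)$ is zero or has a root of multiplicity $\geq3$ only for $x_0=0$. By Gauss's lemma $f=(x-r)^2(x-r')$ with $r,r'\in k[t,t^{-1}]$ and $r$ non-constant. By (\ref{f}) we have $r=r_1t+r_0+r_{-1}t^{-1}$, likewise for $r'$, and $r_1r_1'=r_{-1}r_{-1}'=0$.

If $r_1r_{-1}\neq0$, both critical values $x_0$ of $r$ give a fourfold root, which is impossible. So by symmetry we may assume $r_1\neq0$ and $r_{-1}=r_1'=0$. Then $r_{-1}'\neq0$, since otherwise $f_{-1}=f_{-2}=0$. Now $x_0=r_0$ gives a triple root at $t=0$. A solution $t_0\in k^*$ of $r=r'$ gives a triple root for a second value $x_0=r(t_0)\neq r_0$, a contradiction.
\end{proof}

\subsection{Lemma}\label{ogg}
{\it The surface $Y_g$ is determined by $f_g$. For every admissible $f$ there are $g\in\calG$ and constants $\lambda,\gamma$ with $f_g=\lambda^{-3}f(\lambda x+\gamma,t)$.}

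\begin{proof}
For admissible $f$, the equation $y^2=tf$ defines a rational elliptic surface $J_f$ over the $t$-line. The fibres of its Weierstrass model at $\infty$ and $0$ are $y^2=\varphi_\pm(x)$. Each of them is either smooth or has a node at $x=0$.

By the theory of Ogg and Shafarevich (\cite{CD}, Chapter V, \S 4), a torsor under a rational elliptic surface is determined by its local invariants, and these can be prescribed freely. At a multiplicative fibre there is one local invariant of order 2. At a smooth fibre the invariants of order 2 correspond to the points of order 2, through ${\rm Hom}(\bZ/2,J_f[2])$. Let $Y(f)$ be the torsor with invariants of order 2 at $0,\infty$ and trivial invariants elsewhere, where at a smooth fibre we choose the point $x=0$. It has two double fibres, so it is an Enriques surface.

We check that $Y_g=Y(f_g)$. In the invariant coordinates $u'=u/s$, $w'=sw$, the generic fibre of $Y_g$ is $w'^2=t\,g(s,su')$. Its Jacobian is $J_{f_g}$, and the multiple fibres are the double fibres at $0,\infty$. Suppose that the fibre at $t=0$ is smooth. At $s=0$ the quartic $s^2g$ is even in $u$, with distinct roots. So the roots of $g$ are power series satisfying $u_2(s)=-u_1(-s)$ and $u_4(s)=-u_3(-s)$. The local Galois group permutes the branch points $u_i/s$ as $(12)(34)$. By (R3) the local invariant is given by the root
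$$x=g_0-g_2(u_1u_2+u_3u_4)$$
of $f_g$. Here $s^2x$ vanishes at $s=0$, so this root gives the point $x=0$ of the fibre. The same holds at $\infty$.

Finally let $f$ be admissible. By Lemma \ref{horikawa}, $Y(f)\cong Y_g$ over the $t$-line for some $g$. The induced isomorphism of minimal Weierstrass models has the form $x\mapsto\lambda x+r_1t+r_0+r_{-1}t^{-1}$. It preserves the point $x=0$ of each of the two fibres, since that point is either the node or is determined by the local invariant. Hence $r_1=r_{-1}=0$.
\end{proof}

\subsection{Proposition}\label{mu}
{\it The morphism $\mu:\calG\times G\to\bA^{14}$, $(g,\psi)\mapsto\psi\cdot Q_g$, is flat and generically smooth. Its image is the set of admissible quintics.}

\begin{proof}
The image is given by the three preceding lemmas. For flatness we may assume that $k$ is uncountable. By Lemmas \ref{finite} and \ref{ogg}, the $g$ with $Q_g\sim Q$ define finitely many Enriques surfaces. Each has countably many pairs $(F_1,F_2)$, so these $g$ lie in countably many orbits of a 3-dimensional torus. The stabilizer of $Q$ in $G$ is finite. Thus the fibres of $\mu$ have dimension $3=17-14$, and $\mu$ is flat.

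For generic smoothness it suffices to show that each of the maps
$$\bA^{14}\to\bA^{13},\ (g,\gamma)\mapsto f_g(x+\gamma,t),\qquad\quad \rho:\bA^{13}\to\bA^{12}$$
has a differential with one-dimensional kernel at a general point. Quartics with fewer than three distinct roots have codimension 2. So for general $g$ and $f$, all the quartics $s^2g(s,\cdot)$, $s\in\bP^1$, and $f(x,\cdot)$, $x\in\bA^1$, have at least three distinct roots.

Let $(\dot g,\dot\gamma)$ be in the first kernel. By (R2), $\dot g=\xi(s)g$ with $\xi$ regular on $\bP^1$, hence constant. As $\dot g$ has the shape (\ref{g}), it is a multiple of $u\partial_ug$. This leaves $f_g$ unchanged, so $\dot\gamma=0$.

Let $\dot f$ be in the second kernel. Again $\dot f=(\xi_+e_++\xi_0e_0+\xi_-e_-)f$ with polynomials $\xi_\pm,\xi_0\in k[x]$, where $e_0t^i=it^i$ and $e_\pm t^i=(2\mp i)t^{i\pm1}$. Thus
$$\dot f_{\pm2}=\xi_\pm f_{\pm1}\pm2\xi_0f_{\pm2},\qquad
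\dot f_{\pm1}=2\xi_\pm f_0\pm\xi_0f_{\pm1}+4\xi_\mp f_{\pm2}.$$
Suppose that $n=\max(\deg\xi_0,1+\deg\xi_+,1+\deg\xi_-)$ is positive. The coefficients of $x^{n+1}$ in $\dot f_{\pm2}$ and of $x^{n+2}$ in $\dot f_{\pm1}$ vanish. For each sign, these are two linear equations with determinant $\pm d_\pm\neq0$ for the coefficient of $x^{n-1}$ in $\xi_\pm$ and that of $x^n$ in $\xi_0$. This contradicts the choice of $n$. Hence $\dot f$ is a multiple of $t\partial_tf$.
\end{proof}

\section{Periods}\label{periods}

In this section $k=\bC$. The anti-invariant part of $H^2(X_g,\bZ)$ is isomorphic to
$$L=U\oplus U(2)\oplus E_8(2),$$
and the invariant part to $U(2)\oplus E_8(2)$. Let $\calD$ be a connected component of the period domain of $L$. Let $\Gamma\subset{\rm O}(L)$ be its stabilizer and $\tilde\Gamma$ the kernel of the surjection $\Gamma\to{\rm O}(q_L)\cong{\rm O}^+(10,\bF_2)$. Let $\calH$ be the union of the hyperplanes orthogonal to $(-2)$-vectors. The period map is a bijection from the isomorphism classes of Enriques surfaces onto $(\calD\setminus\calH)/\Gamma$ (\cite{Ho}, \cite{Na}).

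For admissible $Q$, the zero section and the fibre at $\infty$ of $W_Q$ span a lattice $U\oplus D_8$. We denote its orthogonal complement in $H^2(W_Q,\bZ)$ by $T_Q$. It is isomorphic to the even lattice $L^*(2)\cong U(2)\oplus U\oplus E_8$. This coincidence is the basis of \cite{K1}.

\subsection{Lemma}\label{torelli}
{\it If $T_Q$ and $T_{Q'}$ are Hodge isometric, then $Q\sim Q'$.}

\begin{proof}
The group ${\rm O}(q_{D_8})$ is generated by the diagram automorphism. So the isometry extends to $H^2$ in a way that preserves the fibre class, the zero section and the set of components at $\infty$. The components of the other reducible fibres which miss the zero section lie in $T_Q$. After composing with reflections in them, the isometry preserves the ample cone. By the Torelli theorem for $K3$ surfaces it comes from an isomorphism of elliptic surfaces. This has the form $x\mapsto\lambda x+\gamma$, $z\mapsto\lambda'z+r(x)$ with a polynomial $r$. As $x\to\infty$, each of $Q,Q'$ has one root asymptotic to $-x^3$ and two roots of size $O(x)$. Hence $\deg r\leq1$ and $\lambda'=\lambda^3$.
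\end{proof}

\subsection{Theorem}\label{period}
{\it For every $g\in\calG$ there is a Hodge isometry $L^*(2)\cong T_{Q_g}$, where $L$ carries the period of $Y_g$. Consequently $Y_g\cong Y_{g'}$ if and only if $Q_g\sim Q_{g'}$.}

\begin{proof}
The second assertion follows from the first and the two Torelli theorems. Both periods are continuous maps $\calG\to\calD/\Gamma$, by simultaneous resolution. So we may assume that $g$ is very general. Then $L$ is the transcendental lattice of $X_g$, and its only rational Hodge isometries are $\pm1$.

Put $f=f_g$, and let $X'$, $Z$, $W$ be the $K3$ surfaces
$$X':y^2=f(x,s^2),\qquad Z:y^2=f(x,t),\qquad W:y^2=Q_g .$$
Denote their transcendental lattices by $T_{X'},T_Z,T_W$. The transcendental lattice of an elliptic $K3$ surface embeds in that of its Jacobian, with index equal to the multisection index (\cite{Hu}, Chapter 11). Hence $L\subset T_{X'}$ with index 2, and $T_Z\subset T_W$.

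The surfaces $X'$ and $Z$ are related by the symplectic involution $\iota(x,s,y)=(x,-s,y)$. So all these $K3$ surfaces have Picard number 10. The fibration $t$ on $Z$ has fibres of type ${\rm I}_0^*$ at $0,\infty$. By the height formula neither $Z$ nor $W$ has a non-zero torsion section. Hence their Picard lattices are $U\oplus D_4\oplus D_4$ and $U\oplus D_8$. In particular $T_W=T_{Q_g}$ contains $T_Z$ with index 2.

We next compare $T_{X'}$ with $T_Z$. Write ${\rm Pic}(X')=U\oplus E$. The involution $(x,s,y)\mapsto(x,-s,-y)$ has quotient $J_f$, of Picard number 10, so it acts trivially on ${\rm Pic}(X')$. The fibres at $s=0,\infty$ are smooth and the others are moved, so there are no reducible fibres. Thus the inversion $y\mapsto -y$, and hence $\iota$, acts on $E$ as $-1$. The push-forward $\pi_*:H^2(X',\bZ)\to H^2(Z,\bZ)$ therefore kills $E$, and it doubles the form on $T_{X'}$. Every element of $T_{X'}^*$ is the projection of a class in the unimodular lattice $U^\perp$. So $\pi_*$ embeds $T_{X'}^*(2)$ in $T_Z$. Both lattices have determinant $2^4$, and we get
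$$T_Z=T_{X'}^*(2)\subset L^*(2).$$

Thus $L^*(2)$ and $T_W$ are two even overlattices of $T_Z$ of index 2. They correspond to non-zero isotropic vectors of $A_{T_Z}\cong A_{D_4}\oplus A_{D_4}$. Such a vector is a pair of non-zero elements of $A_{D_4}$. Equivalently it is a choice of a non-identity simple component in each of the two fibres of type ${\rm I}_0^*$, that is, of a root of $\varphi_+$ and a root of $\varphi_-$.

Over a Zariski open subset of $\calG$ the lattices $L^*(2)$, $T_Z$, $T_W$ form variations of Hodge structure. There are only countably many rational isometries between them. By Baire's theorem, those found above at very general points extend locally to isomorphisms of variations. They are unique up to sign, so both overlattices are invariant under the monodromy. By (\ref{d}), neither $d_+$ nor $d_-$ is a square in $\bC(\calG)$. So the only invariant pair of roots is $(0,0)$, and $L^*(2)=T_W$.
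\end{proof}

For $a\in A_L$ with $q_L(a)=1$, let $\calH_a$ be the union of the hyperplanes $r^\perp$, where $r\in L$ is a $(-4)$-vector with $r/2\in L^*$ of class $a$. The union of the $\calH_a$ parametrizes nodal Enriques surfaces \cite{Na}. The vectors $r/2$ are exactly the $(-2)$-vectors of $L^*(2)$, and those orthogonal to the period form the root system of the singularities of $y^2=Q$. We obtain the following.

\subsection{Corollary}\label{node}
{\it The affine curve $Q_g=0$ is smooth if and only if the period of $Y_g$ lies on no $\calH_a$. At a general point of $\calH_a$ its only singularity is one node.}

\section{The moduli space}\label{moduli}

We return to an arbitrary field $k$ with $p\neq2$. Consider reduced quintics with $d=1$, together with an ordering of the roots of $B_3$. Modulo translations of $x$ they form an affine space $\bA^{10}$, as one sees by moving the first root to $0$. The quotient of this space by $\mathfrak S_3\times\mu_4$ is a normal affine variety $\bar\calQ$. It receives a separable morphism from $\{d\neq0\}\subset\bA^{14}$, whose fibres are the equivalence classes. Let $\calQ\subset\bar\calQ$ be the open set of admissible classes. It is the complement of the curve (\ref{boundary}).

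If $p\neq3$, we can bring $Q_g$ by unique translations to the form
\begin{equation}\label{normal}
z^3+(x^3+I_2x+I_3)z^2+(I_4x^2+I_5x+I_6)z+J_4x^5+J_5x^4+\cdots+J_9 .
\end{equation}
Here $I_n$ and $J_n$ are homogeneous polynomials of degree $n$ in the $g_{ij}$. For example $J_4=-64\prod g_{\pm2,\pm2}$. Then $\bar\calQ$ is the open set $J_4\neq0$ in
$$\bP(2,3,4,5,6,4,5,6,7,8,9).$$

In the next theorem, coarse moduli spaces are understood in the category of separated schemes of finite type over $k$.

\subsection{Theorem}\label{main}
{\it Let $k$ be algebraically closed of characteristic $\neq2$. Then $Y_g\mapsto Q_g$ is a well-defined bijection from the isomorphism classes of Enriques surfaces over $k$ to the equivalence classes of admissible quintics. It makes $\calQ$ a coarse moduli space for Enriques surfaces.}

\begin{proof}
Surjectivity is part of Proposition \ref{mu}. For $p=0$ the bijection follows from Theorem \ref{period} and the Lefschetz principle. Let $p>2$, and let $\Lambda$ be the ring of Witt vectors of $k$.

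Suppose $Y_g\cong Y_{g'}$. Lift this surface to $\Lambda$ (\cite{Li}). By Lemma \ref{horikawa}, $g$ and $g'$ lift to two equations $\tilde g,\tilde g'$ of the lifted surface. So the reduced forms of $Q_{\tilde g}$ and $Q_{\tilde g'}$ are related, over a finite extension of the fraction field, by a transformation (\ref{equiv}) with $\alpha=\beta=0$. Here $\lambda$ is a unit, because $\lambda^4$ is the ratio of the two values of $d$. Also $\gamma$ is integral, because $\lambda x+\gamma$ maps the roots of one monic cubic $B_3$ to those of the other. Reducing the transformation gives $Q_g\sim Q_{g'}$.

Conversely suppose $Q_g=\psi\cdot Q_{g'}$ with $\psi\in G$. Lift $g$ to $\tilde g$ over $\Lambda$. The morphism $\mu$ is defined over $\Lambda$, and by Proposition \ref{mu} it is flat at the points of the special fibre. So $\mu^{-1}(Q_{\tilde g})$ is flat over $\Lambda$ at $(g',\psi)$. This point therefore lifts to a finite extension of $\Lambda$, and we get a lifting $\tilde g'$ of $g'$ with $Q_{\tilde g'}\sim Q_{\tilde g}$. By the case $p=0$, the geometric generic fibres of the two families are isomorphic. After a further finite extension both families have simultaneous resolutions \cite{Ar}, which are projective since $H^2(\calO)=0$. Their special fibres $Y_g$, $Y_{g'}$ are not ruled, so they are birational by the theorem of Matsusaka and Mumford \cite{MM}. Being minimal, they are isomorphic. This proves the bijection.

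It remains to treat families. By Lemma \ref{horikawa}, a family over $S$ gives morphisms to $\calQ$ \'etale locally on $S$. That these agree can be checked on Artinian subschemes of $S$. These map to universal deformation spaces of Enriques surfaces, which are smooth and carry projective families. There the morphisms agree because they agree at all geometric points. So we have a natural morphism $S\to\calQ$.

Let a natural transformation from families to a scheme $M$ be given. It induces a map $\phi:\calQ(k)\to M(k)$. An open subset of $\calG$ carries a smooth family, and $\calG\to\calQ$ is separable by Proposition \ref{mu}. Hence $\phi$ is a morphism on a dense open set. Let $\Phi$ be the closure of its graph in $\calQ\times\bar M$, for a compactification $\bar M$ of $M$. Through any point $(Q,m)\in\Phi$ choose a curve in $\Phi$ meeting that graph. Since $\mu$ is flat, a finite cover of this curve lifts to $\calG$ near the point. By simultaneous resolution a further cover carries a family of Enriques surfaces. Hence $m=\phi(Q)$. So $\Phi\to\calQ$ is proper, birational and bijective. As $\calQ$ is normal, $\phi$ is a morphism.
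\end{proof}

\subsection{Corollary}\label{cor}
{\it Let $p\neq2$.

{\rm (1)} The moduli space of Enriques surfaces is rational and quasi-affine. In particular, all fibres of a smooth family of Enriques surfaces over a connected proper base are isomorphic.

{\rm (2)} For odd $q$, exactly $q^{10}-q$ isomorphism classes of Enriques surfaces over $\bar\bF_q$ are fixed by the Frobenius of $\bF_q$.}

\begin{proof}
Weighted projective spaces are rational. For $p=3$, a general class has a unique reduced representative with $B_3=x^3+x^2+{\rm const}$, depending rationally on $Q$, and these representatives form an affine space. This proves (1). By Lang's theorem, each Frobenius stable orbit of $G$ with $d\neq0$ has $|G(\bF_q)|=q^3(q-1)$ rational points. So there are $q^{13}(q-1)/q^3(q-1)=q^{10}$ such orbits, and $q$ of them are of the form (\ref{boundary}).
\end{proof}

\section{Nets of quadrics}\label{nets}

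From now on $k=\bC$. Let $C$ be the normalization of the quintic of $Y$, and let $c\in C$ be the point over the cusp. By Corollary \ref{node}, $C$ has genus 5 for general $Y$. For general nodal $Y$ it has genus 4, and we then denote it by $C'$.

Projection from the node is a $g^1_3$ on $C'$ which ramifies at $c$. Conversely, let $2c+e$ be a member of a $g^1_3$ on a general curve of genus 4. Then $|K-e|$ gives a quintic with a cusp and a node. Each of the two $g^1_3$ has 12 ramification points. So $Y\mapsto C'$ is a map of degree 24 from the moduli space of nodal Enriques surfaces to $\calM_4$ (see \cite{DK}, \S 7). By Theorem \ref{period}, $Y\mapsto(C',c)$ is the birational map $\Upsilon''$ which \cite{DK} defines by periods. Indeed the lattice $U(2)\oplus\langle2\rangle\oplus E_8$ used there is the orthogonal complement of $r/2$ in $L^*(2)$.

We recall a construction from \cite{DK}, \S 7. Let $h$ be a nef class on $Y$ with $h^2=2$. Then $|2h|$ is a double cover of a quartic del Pezzo surface in $\bP^4$. Its branch curve is the base locus of a net of quadrics, whose discriminant is a plane quintic $\Delta$. The quadrics containing the del Pezzo surface form a line $\ell$ in the net. In general $\Delta$ has two nodes $n_1,n_2$, its normalization $\tilde\Delta$ has genus 4, and $\ell\cdot\Delta=2n_1+2n_2+o$. If $h=F_1+F_2$, then $o$ is a smooth point. For a general {\it degenerate} pair $(Y,h)$, where $h$ is the sum of a fibre and a smooth rational bisection, $\ell$ is tangent to a branch at $n_1$. We then let $o\in\tilde\Delta$ be the point of this branch.

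The second part of the following theorem is Conjecture 7.1 of \cite{DK}.

\subsection{Theorem}\label{net}
{\it {\rm (1)} For general $(Y,h)$, the curve $C$ parametrizes the partitions into two pairs of the fibres of the projection of $\Delta$ from $o$.

{\rm (2)} For a general degenerate pair $(Y,h)$, we have $(\tilde\Delta,o)\cong(C',c)$.}

\begin{proof}
(1) The map to $\bP^4$ is $(y_0:\cdots:y_4)=(1:su:1/su:s/u:u/s)$, with image $y_0^2=y_1y_2=y_3y_4$. Write $g=E+O$, where $E$ and $O$ collect the terms with $j$ even and odd respectively. We can regard $E$ as a quadratic form and $O$ as a linear form in $y_1,\dots,y_4$. The net is
$$E+y_0O+x(y_0^2-y_1y_2)+\nu(y_1y_2-y_3y_4),$$
and the projection from $o$ is $x$.

Complete the square in $y_0$. The four points of $\Delta$ over $x$ become the singular members of a pencil of quadrics in $\bP^3$. The base curve of the pencil is
$$E-x-O^2/4x=0$$
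on the quadric $y_1y_2=y_3y_4$, which is $\bP^1\times\bP^1$ with coordinates $t=s^2$, $v=u^2$. It is classical that the partitions of the four singular members correspond to the points of order 2 on the Jacobian of the base curve. On the other hand, the discriminant of its equation with respect to $v$ is
$$\Bigl(g_0-x-\frac{g_1g_{-1}}{2x}\Bigr)^2-4\Bigl(g_2-\frac{g_1^2}{4x}\Bigr)\Bigl(g_{-2}-\frac{g_{-1}^2}{4x}\Bigr)=\frac{f_g}{x}.$$
By (R3) these points of order 2 are the roots of $Q_g$. This proves (1).

The fibre of $\tilde\Delta$ over $x=\infty$ consists of the four branches at $n_1,n_2$. Their partition according to the nodes is defined over $\bC(\calG)$. So it corresponds to $c$, because the other two points of $C$ over $\infty$ are conjugate by (\ref{d}).

(2) Deform $(Y,h)$ over a disc to general pairs. The nets, and the pointed curves $(\tilde\Delta,o)$, vary in a family. Let $o'$ be the second point over $n_1$ in the special fibre. There the pencil of lines through $o$ acquires the base point $o'$. So the fourfold covers in (1) degenerate to the union of a triple cover $\tilde\Delta\to\bP^1$ and a section attached at $o'$. This cover is \'etale over $x=\infty$, where its fibre consists of a point of the section (the limit of a branch at $n_1$), the point $o$, and the two points over $n_2$.

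Over the \'etale locus, a partition is determined by the partner of the point of the section. So the curves of partitions degenerate to an open subset of $\tilde\Delta$, and $c$ tends to $o$. By Lemma \ref{horikawa} and Theorem \ref{main}, the same pointed curves also degenerate to the nodal quintic of $Y$, with normalization $(C',c)$. A stable curve of genus 5 has at most one component of geometric genus 4. The uniqueness of stable pointed limits gives $(\tilde\Delta,o)\cong(C',c)$.
\end{proof}

\section{Automorphic forms}\label{forms}

We regard $q_L$ as a quadratic form on $A_L\cong\bF_2^{10}$ and write $v\cdot w$ for its polar form. Consider the 5-dimensional subspaces $V\subset A_L$ on which the polar form vanishes and $q_L$ does not. These are the {\it maximal totally singular subspaces} of \cite{K2}. The kernel of $q_L|V$ lies in exactly two maximal subspaces $I^+,I^-$ on which $q_L$ vanishes.

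We use the following results of Kond\=o \cite{K2} (see also \cite{K3}, \S 6). Borcherds' additive lifting \cite{B2} is linear and $\Gamma$-equivariant. It sends the difference of the characteristic functions of $I^+$ and $I^-$ to a holomorphic automorphic form $F_V$ of weight 4 for $\tilde\Gamma$, defined up to sign. Its divisor is
\begin{equation}\label{divisor}
(F_V)=\sum_{a\in V,\ q_L(a)=1}\calH_a .
\end{equation}

Let $\calD^o$ be the complement in $\calD$ of $\calH$ and all the $\calH_a$. A point of $\calD^o$ gives a trigonal curve $C$ of genus 5. Its canonical class is $2g^1_3+2c$, so $\vartheta=g^1_3+c$ is a theta characteristic with $h^0(\vartheta)=2$.

\subsection{Lemma}\label{level}
{\it There is a natural isomorphism $A_L\cong{\rm Jac}(C)[2]$, under which $q_L(v)\equiv h^0(\vartheta+v)\bmod 2$. Moreover $\vartheta$ is the only effective even theta characteristic of $C$.}

\begin{proof}
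The involution $\tau:y\mapsto-y$ of $W=W_Q$ acts as $1$ on $U\oplus D_8$ and as $-1$ on $T=T_Q=L^*(2)$. Its fixed locus consists of $C$ and rational curves. The localization theorem in equivariant cohomology gives
$$H^5_\tau(W,\bZ)\cong H^5_\tau(W^\tau,\bZ)=H^1(C,\bF_2).$$
In the spectral sequence for the left side, the only non-zero term of total degree 5 is
$$H^3(\langle\tau\rangle,H^2(W,\bZ))=T/2T^*=L^*/L.$$
The differential leaving it vanishes because there is a fixed point. The differential entering it vanishes because the class of a fixed point is equivariant. This gives the isomorphism.

The function $h^0(\vartheta+v)\bmod 2$ on $A_L$ is locally constant on the connected set $\calD^o$, so it is invariant under ${\rm O}(q_L)$. It has 528 zeros, since $\vartheta$ is even. The orbits of ${\rm O}(q_L)$ have sizes $1$, $527$ and $496$. Hence the function is $q_L$.

Finally let $\kappa$ be a theta characteristic with $h^0(\kappa)\geq2$. The kernel of $H^0(g^1_3)\otimes H^0(\kappa)\to H^0(\kappa+g^1_3)$ is $H^0(\kappa-g^1_3)$, and the target has dimension $3+h^0(\kappa-g^1_3)$. So $\kappa=g^1_3+c_1$ for a point $c_1$ with $2c_1\sim2c$. As $C$ is not hyperelliptic, $c_1=c$.
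\end{proof}

For $v\neq 0$ with $q_L(v)=0$, let $\theta_v$ be the theta constant of $C$ with characteristic $\vartheta+v$. The ratios of the $\theta_v^8$ are well-defined $\tilde\Gamma$-invariant functions on $\calD^o$, without zeros or poles. They are rational functions on $\calD/\tilde\Gamma$, because the period map is algebraic by Borel's extension theorem. Put
$$S_V=\{v\in A_L\ |\ v\cdot w=q_L(w)\ \hbox{for all}\ w\in V\},\qquad P_V=\prod_{v\in S_V}\theta_v .$$
The set $S_V$ is the coset $(I^+\cup I^-)\setminus V$ of $V$. It consists of 32 non-zero isotropic vectors.

\subsection{Lemma}\label{order}
{\it Let $Q$ correspond to a general point of $r^\perp\subset\calH_a$, and consider the quintics $Q-\epsilon$. Their periods form a disc transversal to $r^\perp$, with parameter $\sqrt\epsilon$. In a suitable symplectic basis, $\theta_v^8$ has order $1$ in $\epsilon$ if $v\cdot a=0$. If $v\cdot a=1$, then $\theta_v^8$ and $\theta_{v+a}^8$ tend to the eighth power of the same non-zero theta constant of $C'$.}

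\begin{proof}
Near the node the surface is $y^2=x'z'-\epsilon$. The integral of $dx\,dz/y$ over the vanishing sphere is $\sqrt\epsilon$ times a unit, which gives the first assertion. The monodromy is the reflection in $r$, and it acts on $A_L$ as the transvection in $a$. So $a$ is the class of the vanishing cycle of $C$, and ${\rm Jac}(C')[2]=a^\perp/a$.

Take the vanishing cycle as the first $A$-cycle. Let $p_1,p_2\in C'$ be the points over the node. The period matrix is holomorphic in $\epsilon$ except for a term $\log\epsilon/2\pi i$ in the entry $(1,1)$. The rest of its first row tends to $\zeta=\int_{p_1}^{p_2}$, and the remaining block tends to the period matrix of $C'$ (\cite{Fa}, Chapter III).

Let $m=(m',m'')$ be the characteristic of $\vartheta+v$, and let $\bar m$ be obtained by deleting the first entries of $m'$ and $m''$. Adding $a$ changes $m_1''$, and it changes the parity by $m_1'$. Hence $m_1'=q_L(v+a)-q_L(v)=1+v\cdot a$. If $m_1'=0$, the theta constant tends to $\theta[\bar m](0)$. This is non-zero because $C'$ is general in $\calM_4$.

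If $m_1'=1$, then $\bar m$ determines the even characteristic $m$, and the leading term of the theta series is a non-zero multiple of $\epsilon^{1/8}\theta[\bar m](\zeta/2)$. By Riemann's theorem, the $\bar m$ for which this vanishes correspond to the classes of effective divisors $D$ with $2D+p_1\sim K_{C'}+p_2$. Since $p_2$ is a base point of $|K_{C'}+p_2|$, we have $D=p_2+D'$ with $2D'\in|K_{C'}-p_1-p_2|$. This pencil is $e+g^1_3$, where $g^1_3$ is cut by the lines through the node and $2c+e\in g^1_3$. Only one of its members contains $2e$. So the leading term vanishes for at most one $m$. It does vanish for $\vartheta$, and therefore for no other $m$.
\end{proof}

\subsection{Theorem}\label{thomae}
{\it For any two maximal totally singular subspaces $V$, $V'$ we have}
$$\left(\frac{F_V}{F_{V'}}\right)^{32}=\left(\frac{P_{V'}}{P_V}\right)^{8}.$$

\begin{proof}
Let $\phi(V,V')$ be the left side divided by the right side. It has no zeros or poles on $\calD^o$. Let $q_L(a)=1$. If $a\in V$, then $v\cdot a=1$ for all $v\in S_V$. If $a\notin V$, then $v\cdot a=0$ for exactly 16 elements of $S_V$. By (\ref{divisor}) and Lemma \ref{order}, $F_V^{32}P_V^8$ has order 32 in $\sqrt\epsilon$ in both cases. So the divisor of $\phi(V,V')$ is supported on $\calH$.

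The $(-2)$-vectors of $L$ form one ${\rm O}(L)$-orbit \cite{Na}. The stabilizer of a $(-2)$-vector of $U$ contains ${\rm O}(U(2)\oplus E_8(2))$, which surjects onto ${\rm O}(q_L)$. Hence $\calH/\tilde\Gamma$ is irreducible. So $\phi(V,V')$ or its inverse is holomorphic, and it is constant by the Koecher principle.

These constants satisfy $\phi(V,V')\phi(V',V'')=\phi(V,V'')$ and $\phi(\gamma V,\gamma V')=\phi(V,V')$. Hence $\gamma\mapsto\phi(\gamma V,V)$ is a character of ${\rm O}(q_L)$. It is trivial on the transvection in a non-isotropic vector of $V$. The transvections are conjugate and generate the group, so the character is trivial. Since ${\rm O}(q_L)$ is transitive on the subspaces $V$, the theorem follows.
\end{proof}

\section{Cayley symmetroids}\label{symmetroids}

The $K3$ cover of a general nodal Enriques surface is the minimal resolution of a Cayley symmetroid (see \cite{K3}, \S 1). Fix a $(-4)$-vector $r$ with $r/2\in L^*$ of class $a$. Let $\calN$ be the quotient of $r^\perp\subset\calD$ by its stabilizer in $\tilde\Gamma$. This is the moduli space of marked nodal Enriques surfaces. The isomorphism ${\rm Jac}(C')[2]\cong a^\perp/a$ defines a dominant rational map
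\begin{equation}\label{map}
\calN\dashrightarrow\calM_4(2),\qquad Y\mapsto C'.
\end{equation}

The subspaces $V$ containing $a$ correspond, by $V\mapsto\bar V=V/a$, to the $3^3\cdot5\cdot17$ Lagrangian subspaces of $a^\perp/a\cong\bF_2^8$. For these $V$, the restriction $\bar F_V$ of $F_V/\langle\,\cdot\,,r\rangle$ to $r^\perp$ is a non-zero automorphic form of weight 5. These are the forms in Kond\=o's question. Exactly one coset of $\bar V$ consists of even theta characteristics of $C'$. Let $\bar P_V$ be the product of the 16 corresponding theta constants.

\subsection{Theorem}\label{symm}
{\it For $V,V'$ containing $a$ we have
$$\left(\frac{\bar F_V}{\bar F_{V'}}\right)^{32}=\left(\frac{\bar P_{V'}}{\bar P_V}\right)^{16}.$$
The map {\rm (\ref{map})} has degree $24$, and the ratios $\bar F_V/\bar F_{V'}$ generate the subfield $\bC(\calM_4(2))$ of $\bC(\calN)$.}

\begin{proof}
The set $S_V$ consists of 16 pairs $\{v,v+a\}$ with $v\cdot a=1$. So $P_V^8$ tends to $\bar P_V^{16}$ by Lemma \ref{order}, and the formula follows from Theorem \ref{thomae}.

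The stabilizer of $a$ in ${\rm O}(q_L)$ is $\bZ/2\times{\rm Sp}(8,\bF_2)$, where $\bZ/2$ comes from the reflection in $r$. So $\calN$ is a Galois cover of the moduli space of nodal Enriques surfaces, with group a subgroup of ${\rm Sp}(8,\bF_2)$, and (\ref{map}) is equivariant. The map of degree 24 to $\calM_4$ factors through the quotient of $\calM_4(2)$ by this subgroup. Since ${\rm Sp}(8,\bF_2)$ has no proper subgroup of index less than 120 (\cite{At}), the subgroup is the whole group. Hence (\ref{map}) has degree 24.

Put $K=\bC(\calM_4(2))$, and let $K_0$ be the field generated by the ratios $\bar F_V/\bar F_{V'}$. We first show that $K_0\subset K$. Let $\bar V_1,\bar V_2,\bar V_3$ be the Lagrangian subspaces containing a given isotropic subspace of dimension 3. Its inverse image in $a^\perp$ contains a 3-dimensional subspace $I$ on which $q_L$ vanishes. The quadric in $\bP(I^\perp/I)$ is $\bP^1\times\bP^1$ over $\bF_2$. The subspaces $I_i^\pm$ attached to $V_i$ give the two lines through each of the three points of the conic cut by $a^\perp$. So the $I_i^+$ run through one ruling and the $I_i^-$ through the other. By linearity of the lifting, with suitable signs,
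\begin{equation}\label{three}
\bar F_{V_1}+\bar F_{V_2}+\bar F_{V_3}=0 .
\end{equation}
Put $\lambda_i=\bar F_{V_i}/\bar F_{V_3}$ for $i=1,2$. Then $\lambda_i^{32}\in K$, and $\lambda_1$ is not constant, since $\lambda_1^{32}$ vanishes along a divisor of curves with a vanishing theta constant. A Galois conjugate of $(\lambda_1,\lambda_2)$ over $K$ has the form $(\zeta_1\lambda_1,\zeta_2\lambda_2)$ with roots of unity $\zeta_i$. Both pairs satisfy $1+\lambda_1+\lambda_2=0$, which forces $\zeta_1=\zeta_2=1$. Thus $\lambda_i\in K$. Any two Lagrangian subspaces are joined by a chain in which neighbours meet in dimension 3. Hence $K_0\subset K$.

Now let $\theta_m$ denote the 136 even theta constants of $C'$. The group ${\rm Sp}(8,\bF_2)$ is doubly transitive on them. So the product of the $\bar P_V$ which contain the factor $\theta_m$ is $\theta_m^{270}\prod_{n\neq m}\theta_n^{30}$. Thus $K_0$ contains the field $K_1$ generated by the $(\theta_m/\theta_n)^N$, where $N=16\cdot240$. It remains to prove that $K_1=K$.

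By Igusa's theorem (\cite{Ig}, Chapter V), the theta constants embed the Siegel modular variety of level $(4,8)$. So $K$ lies in a Kummer extension of $K_1$, and $K/K_1$ is Galois. Let $\phi$ be an element of its Galois group. The $\theta_m^N$ define a finite morphism on the Satake compactification of level 2. Hence $\phi$ acts biregularly on the normalization of the closure of the Jacobian locus, and it preserves the open set where at most one $\theta_m$ vanishes. This open set is the non-hyperelliptic part of $\calM_4(2)$.

The mapping class group of level 2 acts freely on the non-hyperelliptic part of the Teichm\"uller space, and the hyperelliptic locus has codimension 2. So that part is the universal cover of our open set, and $\phi$ lifts to it. The lifting extends to an automorphism of the Teichm\"uller space, since this is a Stein manifold. By Royden's theorem \cite{Ro}, $\phi$ is induced by an element of ${\rm Sp}(8,\bF_2)$. This element fixes every $(\theta_m/\theta_n)^N$, hence every even characteristic. So $\phi=1$.
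\end{proof}

\subsection{Remark}
{\it An isotropic subspace of dimension $3$ in genus $4$ has three cosets consisting of even characteristics. Let $\pi_1,\pi_2,\pi_3$ be the corresponding products of eight theta constants. With a suitable numbering, $\bar P_{V_i}=\pi_1\pi_2\pi_3/\pi_i$. Up to roots of unity, the linear relation {\rm (\ref{three})} among Kond\=o's forms is therefore Schottky's relation
$$\sqrt{\pi_1}\pm\sqrt{\pi_2}\pm\sqrt{\pi_3}=0$$
for Jacobians of genus $4$. By Theorem {\rm \ref{symm}} the forms determine the curve $C'$ with its level structure. The only datum of a general marked nodal Enriques surface which they do not determine is the choice of $c$ among the $24$ ramification points.}

\begin{thebibliography}{CMW}

\bibitem[Ar]{Ar} M. Artin, {\it Algebraic construction of Brieskorn's resolutions}, J. Algebra {\bf 29} (1974), 330--348.

\bibitem[At]{At} J. H. Conway et al., {\it Atlas of finite groups}, Oxford Univ. Press, 1985.

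\bibitem[B1]{B1} R. Borcherds, {\it The moduli space of Enriques surfaces and the fake monster Lie superalgebra}, Topology {\bf 35} (1996), 699--710.

\bibitem[B2]{B2} R. Borcherds, {\it Automorphic forms with singularities on Grassmannians}, Invent. Math. {\bf 132} (1998), 491--562.

\bibitem[CMW]{CMW} A. Clingher, A. Malmendier, B. Williams, {\it Orthogonal modular forms and E-string limits for $U\oplus D_8(-1)$-polarized $K3$ surfaces}, arXiv:2609.37420.

\bibitem[Co]{Co} A. Coble, {\it Algebraic geometry and theta functions}, Amer. Math. Soc. Colloq. Publ. {\bf 10}, 1929.

\bibitem[CD]{CD} F. Cossec, I. Dolgachev, {\it Enriques surfaces I}, Progress in Math. {\bf 76}, Birkh\"auser, 1989.

\bibitem[CFS]{CFS} J. Cremona, T. Fisher, M. Stoll, {\it Minimisation and reduction of $2$-, $3$- and $4$-coverings of elliptic curves}, Algebra Number Theory {\bf 4} (2010), 763--820.

\bibitem[DS]{DS} F. Dalla Piazza, R. Salvati Manni, {\it On the Coble quartic and Fourier-Jacobi expansion of theta relations}, arXiv:1304.7659.

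\bibitem[DK]{DK} I. Dolgachev, S. Kond\=o, {\it The rationality of the moduli spaces of Coble surfaces and of nodal Enriques surfaces}, Izv. Math. {\bf 77} (2013), 509--524; numbering as in arXiv:1201.6093.

\bibitem[Fa]{Fa} J. Fay, {\it Theta functions on Riemann surfaces}, Lecture Notes in Math. {\bf 352}, Springer, 1973.

\bibitem[Ho]{Ho} E. Horikawa, {\it On the periods of Enriques surfaces I, II}, Math. Ann. {\bf 234} (1978), 73--88; {\bf 235} (1978), 217--246.

\bibitem[Hu]{Hu} D. Huybrechts, {\it Lectures on $K3$ surfaces}, Cambridge Univ. Press, 2016.

\bibitem[Ig]{Ig} J. Igusa, {\it Theta functions}, Springer, 1972.

\bibitem[KMY]{KMY} S. Kawaguchi, S. Mukai, K.-I. Yoshikawa, {\it Resultants and the Borcherds $\Phi$-function}, arXiv:1308.6454.

\bibitem[K1]{K1} S. Kond\=o, {\it The rationality of the moduli space of Enriques surfaces}, Compositio Math. {\bf 91} (1994), 159--173.

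\bibitem[K2]{K2} S. Kond\=o, {\it The moduli space of Enriques surfaces and Borcherds products}, J. Algebraic Geom. {\bf 11} (2002), 601--627.

\bibitem[K3]{K3} S. Kond\=o, {\it The moduli space of Hessian quartic surfaces and automorphic forms}, arXiv:1111.0412.

\bibitem[K4]{K4} S. Kond\=o, {\it Moduli of plane quartics, G\"opel invariants and Borcherds products}, arXiv:0906.2598.

\bibitem[Li]{Li} C. Liedtke, {\it Arithmetic moduli and lifting of Enriques surfaces}, J. reine angew. Math. {\bf 706} (2015), 35--65.

\bibitem[MY]{MY} S. Ma, K.-I. Yoshikawa, {\it $K3$ surfaces with involution, equivariant analytic torsion, and automorphic forms on the moduli space IV}, Compositio Math. {\bf 156} (2020).

\bibitem[MM]{MM} T. Matsusaka, D. Mumford, {\it Two fundamental theorems on deformations of polarized varieties}, Amer. J. Math. {\bf 86} (1964), 668--684.

\bibitem[Na]{Na} Y. Namikawa, {\it Periods of Enriques surfaces}, Math. Ann. {\bf 270} (1985), 201--222.

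\bibitem[Ro]{Ro} H. L. Royden, {\it Automorphisms and isometries of Teichm\"uller space}, Ann. of Math. Studies {\bf 66} (1971), 369--383.

\bibitem[Sc]{Sc} F. Schottky, {\it \"Uber die Moduln der Thetafunctionen}, Acta Math. {\bf 27} (1903), 235--288.

\bibitem[WW]{WW} H. Wang, B. Williams, {\it On some free algebras of orthogonal modular forms}, Adv. Math. {\bf 373} (2020), 107332.

\end{thebibliography}

\end{document}
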